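\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,natbib,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

\title{Acceleration Meets Information: Optimal Bits, Rounds and Passes\\ for Separable Minimax Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

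\begin{abstract}
We prove that the accelerated rate for bilinearly coupled strongly convex-strongly concave minimax optimization remains optimal when the first-order oracle is removed. Let $K=\sqrt{L_f/\mu_f}+\sqrt{L_g/\mu_g}+\|B\|/\sqrt{\mu_f\mu_g}$. Split the objective between two machines that see their parts in full, compute without limit, and exchange arbitrary messages. In dimension $d\ge\poly(K/\eps)$, finding an $\eps$-accurate solution takes $\Theta(dK\log(1/\eps))$ bits, however many rounds are used. It also takes $\Omega(K\log(1/\eps))$ rounds unless $d^2/\poly(K/\eps)$ bits are sent. One protocol attains both bounds. Consequently, a streaming algorithm with up to $d^2/\poly(K/\eps)$ bits of memory needs as many passes as an accelerated method needs iterations, up to a constant. The lower bounds hold for randomized algorithms and quadratic objectives, and they include convex minimization with $K\asymp\sqrt\kappa$. To our knowledge, they are the first lower bounds on bits, rounds or passes that match acceleration without restricting how iterates or messages are formed.
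\end{abstract}

\section{Introduction}

Minimax formulations arise in robust learning, policy evaluation and constrained estimation. A basic family is the bilinearly coupled separable problem
\begin{equation}\label{eq:problem}
\min_{x\in\RR^d}\max_{y\in\RR^d}\ \cL(x,y)=f(x)+x^\top By-g(y).
\end{equation}
Here $f$ is $\mu_f$-strongly convex and $L_f$-smooth, $g$ is $\mu_g$-strongly convex and $L_g$-smooth, and $\|B\|\le L_H$. Put
\[
\kappa_f=\frac{L_f}{\mu_f},\qquad \kappa_g=\frac{L_g}{\mu_g},\qquad \kappa_B=\frac{L_H}{\sqrt{\mu_f\mu_g}},\qquad K=\sqrt{\kappa_f}+\sqrt{\kappa_g}+\kappa_B .
\]
Several methods solve \eqref{eq:problem} in $O(K\log(1/\eps))$ iterations \citep{kovalev,theku,jin}. Among them is the single-call AG-OG method of \citet{li}, which combines Nesterov's acceleration with optimistic gradients. These methods are called optimal because of a matching lower bound of \citet{zhang}.

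That lower bound applies to algorithms that learn about the objective through first-order steps. Its hard instance is a structured quadratic, which is easy for an algorithm that may inspect the coefficients. In large problems the coefficients usually are available, and the expense lies in moving them. The relevant costs are bits sent, rounds of communication, and passes over the data. An algorithm may then use sketches, preconditioners, hashes, or any other function of the data. Can it beat acceleration?

The known bounds leave this open even for minimizing the sum of two quadratics with condition number $\kappa$. The $\Omega(\sqrt\kappa\log(1/\eps))$ round bound of \citet{arjevani} assumes a particular structure for the iterates. The $\Omega(d\log(1/\eps))$ bit bounds of \citet{tsitsiklis} and \citet{korhonen} apply to arbitrary protocols, but do not reflect the factor $\sqrt\kappa$ in the upper bounds.

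In this paper we show that, in high dimension, acceleration cannot be beaten in any of these three costs without nearly quadratic communication or memory.

\subsection{Contributions}
All of the following concern $K\ge K_0$, $\eps\le\eps_0$ and $d\ge(K/\eps)^C$, for absolute constants $K_0,\eps_0,C$.
\begin{enumerate}[label=(\roman*)]
\item \emph{Bits.} Every two-machine protocol for \eqref{eq:problem} sends $\Omega(dK\log(1/\eps))$ bits, with no restriction on interaction [Theorem~\ref{thm:lower}(a)].
\item \emph{Rounds.} Every protocol that sends at most $d^2(\eps/K)^C$ bits uses $\Omega(K\log(1/\eps))$ rounds [Theorem~\ref{thm:lower}(b)]. Some limit on the bits is necessary, because one message of $\tilde O(d^2)$ bits describes a quadratic.
\item \emph{Tightness.} One protocol matches both bounds up to constants, also for nonquadratic $f$ and $g$ [Theorem~\ref{thm:upper}]. For convex minimization, the bit complexity is therefore $\Theta(d\sqrt\kappa\log(1/\eps))$ [Corollary~\ref{cor:min}].
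\item \emph{Passes.} Every streaming algorithm with at most $d^2(\eps/K)^C$ bits of memory makes $\Omega(K\log(1/\eps))$ passes [Corollary~\ref{cor:stream}]. Thus AG-OG is optimal in passes among all such algorithms.
\end{enumerate}
Table~\ref{tab:compare} compares these results with earlier lower bounds.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
Reference & Resource & Lower bound & Algorithms covered\\
\midrule
\citet{zhang} & iterations & $K\log(1/\eps)$ & first-order\\
\citet{arjevani} & rounds & $\sqrt\kappa\log(1/\eps)$ & span-type\\
\citet{tsitsiklis} & bits & $d\log(1/\eps)$ & all deterministic\\
\citet{korhonen} & bits per machine & $d\log(1/\eps)$ & all\\
\midrule
This work & bits & $dK\log(1/\eps)$ & all\\
This work & rounds, passes & $K\log(1/\eps)$ & all within $d^2/\poly(K/\eps)$ bits\\
\bottomrule
\end{tabular}
\caption{Lower bounds up to constants, with the solution in the unit ball. For minimization, $K\asymp\sqrt\kappa$. The last row limits total communication for rounds, and memory for passes.}
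\label{tab:compare}
\end{table}

\subsection{More Related Work}

\paragraph{Rounds and Bits.}
The approach of \citet{arjevani} divides a tridiagonal quadratic between two machines, so that each round uncovers a bounded number of coordinates. Their bound without structural assumptions covers a single round. \citet{scaman} extend the approach to networks. Recently, \citet{luo} gave a method for distributed saddle problems that is communication-optimal within the gradient-span family. \citet{he} prove lower bounds for restricted algorithms with compressed gradients, and \citet{adiana} give accelerated upper bounds with compression. \citet{vempala} and \citet{ghadiri} study the bit complexity of linear systems and regression, including exact and high-precision solutions.

\paragraph{Queries and Memory.}
Randomized matrix-vector lower bounds are due to \citet{simchowitz} and \citet{braverman}. \citet{marsden} prove memory-query tradeoffs for nonsmooth convex optimization. These are oracle results. \citet{dagan} prove quadratic memory bounds for linear prediction in one pass.

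\paragraph{Techniques.}
Our instance is a linear analogue of pointer chasing \citep{nisan}, with the same two matrices reused at every step. Following the posterior mean of a protocol as a martingale, while keeping the posterior variance controlled, is an idea we take from \citet{girish}. Controlling that variance by a Gaussian side observation comes from stochastic localization \citep{eldan,elalaoui}. The new ingredients are a resolvent potential for this martingale and an estimate showing that one machine cannot steer its updates into the directions revealed by the other.

\paragraph{Organization.}
\S\ref{sec:prelim} defines the model. \S\ref{sec:comm} presents the communication bounds, and \S\ref{sec:stream} treats streaming. \S\ref{sec:disc} lists open questions. The appendices contain the proofs.

\paragraph{Notation.}
We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm. Logarithms are natural. The positive constants $c,C$, and those hidden in $O(\cdot)$, are absolute and may change between occurrences.

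\section{Preliminaries}\label{sec:prelim}

Machine $i\in\{1,2\}$ holds $\cL_i(x,y)=f_i(x)+x^\top B_iy-g_i(y)$, and the objective is $\cL=\frac12(\cL_1+\cL_2)$. Write $z=[x;y]$ and $W_i=[\nabla_x\cL_i;-\nabla_y\cL_i]$. The minimax point $z^*$ satisfies $W_1(z^*)+W_2(z^*)=0$. We measure distances in the norm $(\mu_f\|x\|^2+\mu_g\|y\|^2)^{1/2}$, which amounts to rescaling so that $\mu_f=\mu_g=1$.

\begin{assumption}[Convexity, Smoothness and Scale]\label{ass}
For $i=1,2$, the functions $f_i$ and $g_i$ are $1$-strongly convex, $f_i$ is $\kappa_f$-smooth, $g_i$ is $\kappa_g$-smooth, and $\|B_i\|\le\kappa_B$. Moreover, $\|z^*\|\le1$ and $\|W_i(z^*)\|\le2K$.
\end{assumption}

The last two conditions fix the size of the initial error.

\begin{definition}[Protocol]
The machines send messages in alternation, and each message is one round. A message is a nonempty, self-delimiting bit string. It may be any measurable function of the sender's input, the earlier messages, and public or private randomness. At the end, machine 1 outputs $\hat z$. The protocol is \emph{$\eps$-accurate} on an instance if $\PP(\|\hat z-z^*\|\le\eps)\ge2/3$. Its costs are the worst-case number $R$ of rounds and the worst-case total number $N$ of bits.
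\end{definition}

We use the \emph{rectangle property}: for a deterministic protocol, the inputs that produce a given partial transcript form a product set. A message refines only the sender's factor.

\section{Optimal Communication for Separable Minimax Problems}\label{sec:comm}

We first isolate a linear system that captures the difficulty (\S\ref{sec:core}) and bound its communication (\S\ref{sec:potential}). We then transfer the bound to \eqref{eq:problem} and give a matching protocol.

\subsection{A Linear System with Two Random Rotations}\label{sec:core}

Give machine 1 a matrix $U$ and machine 2 a matrix $V$, drawn independently from Haar measure on $SO(n)$. Set
\[
A_1=\begin{pmatrix}0&0\\U&0\end{pmatrix},\qquad A_2=\begin{pmatrix}0&V\\0&0\end{pmatrix},\qquad A=A_1+A_2 .
\]
Let $e$ be the first coordinate vector of $\RR^{2n}$. For $\lambda\ge144$, put $\rho=1-1/\lambda$ and $\theta=1-\rho^2\in[1/\lambda,2/\lambda]$. The task is to approximate
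\[
u^*=(I-\rho A)^{-1}e=\sum_{k\ge0}\rho^kA^ke .
\]
Computing the terms in order advances one power per round. We must exclude every other strategy. A proposed solution can be checked with $\tilde O(n)$ bits, so the argument has to use the order in which information is revealed.

For a matrix $M$ with $\|M\|\le1$, define $u(M)=(I-\rho M)^{-1}e$ and $\Sigma(M)=I-M^\top M$. Then $\|u(M)\|\le\lambda$ and $0\preceq\Sigma(M)\preceq I$. Squaring the identity $\rho Mu=u-e$ gives
\begin{equation}\label{eq:conserve}
h(M):=\rho^2\ip{u}{\Sigma u}=2\ip eu-1-\theta\|u\|^2 .
\end{equation}
We have $h(0)=\rho^2$, and $h(A)=0$ because $A$ is orthogonal. If $M$ is a posterior mean of $A$, then $h(M)$ is the posterior mean squared residual of $u(M)$ in the true system.

\subsection{Bounding the Progress of One Message}\label{sec:potential}

For $\xi\in(0,1]$, our potential is
\[
F(M)=\log\Psi(M),\qquad \Psi=\xi+h+2\theta q,\qquad q=\|\Sigma u\|^2 .
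\]
Since $q\le h/\rho^2\le2h$, we have $\xi+h\le\Psi\le\xi+2h$. The correction $2\theta q$ supplies the convexity in the next lemma, which is proved in \S\ref{app:step}.

\begin{lemma}[One Message]\label{lem:step}
Let $M$ and $M+\Delta$ be block antidiagonal matrices of norm at most $1$. Suppose that $\Delta$ is supported on one of the two blocks, and let $M^\circ$ be the part of $M$ on the other block. Let $E$ be an orthogonal projection with $Ee=e$. Put
\[
\delta=\|\Delta\|,\qquad b=\max_{P,Q\in\{E,M^\circ\}}\|P\Delta Q\| .
\]
Then
\begin{align}
\|u(M+\Delta)-u(M)-Du(M)[\Delta]\|&\le2\lambda^3\delta b,\label{eq:s1}\\
\|E(u(M+\Delta)-u(M))\|&\le4\lambda^2b,\label{eq:s2}\\
F(M+\Delta)-F(M)-DF(M)[\Delta]&\ge-36\theta\delta^2-C\lambda^4\xi^{-2}\delta b.\label{eq:s3}
\end{align}
\end{lemma}

\begin{remark}
We call $b$ the \emph{collision} of the update. It is large only if the update both starts and ends in directions already singled out by $E$ or by the other machine. Such an update could close a feedback loop and finish the computation early. We will show that collisions are negligible. Along a martingale, the expected potential then drops by only $O(\theta)$ per unit of quadratic variation. One unit of quadratic variation costs $\Omega(1)$ rounds and $\Omega(n)$ bits.
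\end{remark}

\begin{theorem}\label{thm:core}
There are absolute constants $\lambda_0,\xi_0,c>0$ with the following property. Let $\lambda\ge\lambda_0$, $0<\xi\le\xi_0$, $\Lambda=\lambda/\xi$ and $n\ge\Lambda^{100}$. Then $\theta\,\EE\|u^*\|^2\le1.1$. Suppose, moreover, that the transcript of a protocol determines a vector $\hat u$ with $\PP(\theta\|\hat u-u^*\|^2\le\xi)\ge1/2$, where the probability includes the draw of $U$ and $V$. Then
\begin{enumerate}[label=(\alph*)]
\item $N\ge cn\lambda\log(1/\xi)$;
\item if $N\le n^2\Lambda^{-60}$, then $R\ge c\lambda\log(1/\xi)$.
\end{enumerate}
\end{theorem}

The proof is in \S\ref{app:core}. We have not optimized the exponents.

\subsection{Lower Bounds for Separable Minimax Problems}

Each of the three terms of $K$ can play the role of $\lambda$. This gives our main result, proved in \S\ref{app:lower}.

\begin{theorem}\label{thm:lower}
There are absolute constants $K_0,\eps_0,c,C>0$ with the following property. Let $K\ge K_0$, $0<\eps\le\eps_0$ and $d\ge(K/\eps)^C$. Suppose that a protocol is $\eps$-accurate on every instance of Assumption~\ref{ass} with quadratic $f_i$ and $g_i$. Then
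\begin{enumerate}[label=(\alph*)]
\item $N\ge c\,dK\log(1/\eps)$;
\item if $N\le d^2(\eps/K)^C$, then $R\ge cK\log(1/\eps)$.
\end{enumerate}
\end{theorem}

\subsection{A Matching Protocol}

The upper bound combines two standard tools: Peaceman--Rachford splitting \citep{lions} and unbiased rounding \citep{qsgd}. Define the reflected resolvents and their coupling by
\[
\mathcal R_i=2(I+W_i/K)^{-1}-I,\qquad \mathcal T(a_1,a_2)=(\mathcal R_2a_2,\mathcal R_1a_1).
\]
Both machines store $a=(a_1,a_2)\in\RR^{4d}$, initially zero, and repeat the following steps.
\begin{enumerate}
\item Each machine computes its block $r_i\in\RR^{2d}$ of $r=\mathcal T(a)-a$.
\item It finds the least $s\in\{s_0,2s_0,4s_0,\dots\}$ with $s\ge\|r_i\|$, where $s_0=\eps/\sqrt{2K}$. It rounds each coordinate of $r_i$, randomly and without bias, to an adjacent multiple of $s/\sqrt{2d}$. It sends the result $\hat r_i$.
\item Both machines replace $a$ by the projection of $a+\hat r/2$ onto the ball of radius $5$.
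\end{enumerate}
The output is $(a_1+a_2)/2$.

\begin{theorem}\label{thm:upper}
Under Assumption~\ref{ass}, for $\eps\le1/2$, this protocol is $\eps$-accurate after $O(K\log(1/\eps))$ rounds. Each message has $O(d+\log\log(K/\eps))$ bits.
\end{theorem}

The proof is in \S\ref{app:upper}.

\subsection{Application to Convex Minimization}

Taking $\kappa_g=1$ and $\kappa_B=0$ in Theorems~\ref{thm:lower} and~\ref{thm:upper} makes the variable $y$ trivial.

\begin{corollary}\label{cor:min}
Consider minimizing $f_1+f_2$, where each $f_i$ is $1$-strongly convex and $\kappa$-smooth, with the scale fixed as in Assumption~\ref{ass}. Let $\kappa\ge\kappa_0$, $\eps\le\eps_0$ and $d\ge(\kappa/\eps)^C$. The randomized bit complexity is $\Theta(d\sqrt\kappa\log(1/\eps))$. Protocols with at most $d^2(\eps/\kappa)^C$ bits need $\Omega(\sqrt\kappa\log(1/\eps))$ rounds. Both lower bounds hold for quadratics, that is, for positive definite linear systems.
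\end{corollary}

\subsection{Application to Two-Player Games}

Separability suggests another division of the input, in which each player knows only its own cost. The next corollary is proved in \S\ref{app:lower}.

\begin{corollary}\label{cor:players}
Suppose that machine 1 knows $f$, machine 2 knows $g$, and $B$ is a public multiple of the identity with $\|B\|\le\kappa_B$. Assume that $f$ and $g$ are $1$-strongly convex quadratics with smoothness $\kappa_f$ and $\kappa_g$, and that $\|z^*\|\le1$. Then Theorem~\ref{thm:lower} holds with $K$ replaced by $\min\{\sqrt{\kappa_f},\sqrt{\kappa_g},\kappa_B\}$, even if only $x^*$ is to be approximated.
\end{corollary}

\section{Optimal Pass Complexity in the Streaming Model}\label{sec:stream}

A streaming algorithm repeatedly reads a description of $\cL_1$ followed by a description of $\cL_2$. The descriptions may list coefficients or data points. Between items the algorithm retains $m$ bits. Its state transitions are arbitrary, its randomness is free, and its output is a function of its final state.

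\begin{corollary}\label{cor:stream}
Let $K\ge K_0$, $\eps\le\eps_0$, $d\ge(K/\eps)^C$ and $m\le d^2(\eps/K)^C$. A streaming algorithm that is $\eps$-accurate on all quadratic instances of Assumption~\ref{ass} makes $\Omega(K\log(1/\eps))$ passes.
\end{corollary}

\begin{proof}
The two machines simulate $P$ passes by exchanging the memory state, using $2P$ rounds and $2Pm$ bits. If $P\le K\log(1/\eps)$, this is within the budget of Theorem~\ref{thm:lower}(b), provided that $C$ here exceeds the constant there by $2$.
\end{proof}

AG-OG uses one pass per iteration and stores $O(d)$ numbers. Raising its memory from linear to nearly quadratic therefore cannot improve its worst-case pass count by more than a constant factor.

\section{Discussion}\label{sec:disc}

The rate $K\log(1/\eps)$ was known as the limit of first-order methods. We have shown that it also governs the communication and pass complexity of \eqref{eq:problem} for arbitrary algorithms. The main limitation is the requirement $d\ge\poly(K/\eps)$, with a large exponent. We expect the bit bound to hold until $K\log(1/\eps)$ is of order $d$, and the round bound to hold for budgets up to order $d^2$, but our collision estimate does not reach those ranges. The optimal dependence on the number of machines also remains to be determined.

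\appendix

\section{Proof of Main Results}

We use two groups of standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item In the Frobenius metric, $SO(n)$ has Ricci curvature $(n-2)/4$. Suppose that a probability measure on a compact connected manifold has density $e^{-\phi}$ with $\mathrm{Ric}+\nabla^2\phi\succeq k>0$. Then every $1$-Lipschitz $\psi$ satisfies $\log\EE e^{t(\psi-\EE\psi)}\le t^2/(2k)$. This is the Bakry--\'Emery criterion with Herbst's argument \citep[\S2.3, \S4.4, Appendix F]{agz}.
\item Let $Z$ be an $n\times n$ matrix with independent $\mathcal N(0,1/n)$ entries. Then $\PP(\|Z\|>3)\le e^{-n/2}$. For fixed $P$ and $Q$,
\[
\EE\|PZQ\|_F^2=\frac{\|P\|_F^2\|Q\|_F^2}n,\qquad
\EE\|PZQ\|^2\le\frac Cn\big(\|P\|_F^2\|Q\|^2+\|P\|^2\|Q\|_F^2\big).
\]
The operator norm statements follow from Gordon's bound on the mean and Gaussian concentration \citep[\S10.1]{hmt}. When $Z$ is a block of a larger matrix that is otherwise zero, the right sides remain upper bounds.
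\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:core}}\label{app:core}

Choosing $\lambda_0$ large and $\xi_0$ small lets us absorb absolute constants into powers of $\Lambda$. By averaging, fix the random coins so that the protocol is deterministic. Project $\hat u$ onto the ball of radius $\lambda$, which contains $u^*$. Pad short transcripts with empty messages, so that each has exactly $R\le N$ rounds.

Conclusion (a) is immediate if $N>n\Lambda^2$, and conclusion (b) is immediate if $R>\Lambda^2$. We may therefore assume that one of the following holds:
\[
\text{(i)}\ \ N\le n\Lambda^2;\qquad\qquad \text{(ii)}\ \ R\le\Lambda^2\ \text{ and }\ N\le n^2\Lambda^{-60}.
\]

\paragraph{Step 1: Completing the protocol.}
After round $R$, let the machines run $v\leftarrow e+\rho Av$ from $v=0$ for $\lceil10\lambda\log\Lambda\rceil$ iterations. Each machine announces its block, rounded to a $\Lambda^{-10}$-net of the ball of radius $2\lambda$. The iteration is a $\rho$-contraction, so its result always satisfies
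\begin{equation}\label{eq:v}
\|v-u^*\|\le\Lambda^{-8}.
\end{equation}
This adds at most $\Lambda^2$ messages, each of $O(n\log\Lambda)$ bits. The completed protocol has $T\le R+\Lambda^2\le n^2$ rounds and at most $N'=N+n\Lambda^3$ bits. Let $\Pi_t$ denote its first $t$ messages.

\paragraph{Step 2: Building the martingale.}
Put $\sigma=\Lambda^{15}$. For $i=1,2$, let $Z_i$ have independent $\mathcal N(0,1/n)$ entries on the block of $A_i$ and zeros elsewhere. These matrices are independent of each other and of $(U,V)$. Define
\[
Y_i=A_i+\sigma Z_i,\qquad \cF_t=\sigma(\Pi_t,Y_1,Y_2),\qquad M_{t,i}=\EE[A_i\mid\cF_t],\qquad M_t=M_{t,1}+M_{t,2}.
\]
The observations $Y=(Y_1,Y_2)$ belong to the analysis and are not shown to the machines. Note that $\|M_t\|\le1$.

By the rectangle property, $(A_1,Z_1)$ and $(A_2,Z_2)$ are independent given $\Pi_t$. Hence $M_{t,i}$ is a function of $(\Pi_t,Y_i)$, and it changes only when machine $i$ speaks. In particular, $\Delta_t=M_{t+1}-M_t$ is supported on the speaker's block.

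Let $E_t$ project onto $\mathrm{span}\{e\}$ for $t<R$, and onto $\mathrm{span}\{e,\hat u\}$ for $t\ge R$. This is a function of $\Pi_t$. Let $\delta_t$ and $b_t$ be the quantities of Lemma~\ref{lem:step} for $(M_t,\Delta_t,E_t)$, and set
\[
u_t=u(M_t),\qquad \cQ_t=\sum_{j<t}\EE\,\delta_j^2,\qquad \cB=\sum_{t<T}\EE\,b_t^2 .
\]

Given $Y$, the law of $(U,V)$ is Haar measure tilted by a linear function. The following lemma, proved in \S\ref{app:haar}, controls such measures.

\begin{lemma}\label{lem:haar}
Let $n\ge8$. Let $\nu$ have density proportional to $\exp(\tr H_1^\top U+\tr H_2^\top V)$ on $SO(n)^2$, where $\|H_i\|\le n/16$. Then, for every event $\mathcal A$ of positive probability,
\[
\|\EE_\nu A\|\le\frac{2\max_i\|H_i\|}{n-1},\qquad
\|\EE_\nu[A\mid\mathcal A]-\EE_\nu A\|_F^2\le\frac{16}n\log\frac1{\nu(\mathcal A)} .
\]
\end{lemma}

In our setting $H_i$ is the nonzero block of $nY_i/\sigma^2$, because $\|A_i\|_F$ is constant. Let $\cG$ be the event that $\|Y_1\|,\|Y_2\|\le4\sigma$ and that, given $Y$, the realized transcripts $\Pi_R$ and $\Pi_T$ have probabilities at least $e^{-N-n}$ and $e^{-N'-n}$ respectively. There are at most $2^N$ and $2^{N'}$ such transcripts. Together with (F2), this gives $\PP(\cG^c)\le4e^{-n/2}$.

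On $\cG$ we have $\|H_i\|\le4n/\sigma$. A prefix of a transcript is at least as likely as the transcript. Lemma~\ref{lem:haar} therefore gives, on $\cG$,
\begin{equation}\label{eq:good}
\|M_0\|\le\frac{10}\sigma,\qquad \max_{t\le T}\|M_t-M_0\|_F^2\le S:=\frac{16(N'+n)}n ,
\end{equation}
and also $\|M_R-M_0\|_F^2\le16(N+n)/n$. Every quantity that we estimate using $\cG$ is at most $n^{O(1)}$ in absolute value. Thus $\cG^c$ contributes at most $1/n$ to its expectation.

Martingale increments are orthogonal in the Frobenius inner product, and $\delta_t\le2$. Hence
\begin{equation}\label{eq:Q}
\cQ_R\le\min\{4R,\ 16N/n+17\},\qquad \cQ_T\le\min\{4T,\ S+1\}.
\end{equation}

\paragraph{Step 3: Showing that collisions are negligible.}
This is the only step that needs the observations $Y$. The next lemma is proved in \S\ref{app:collision}.

\begin{lemma}\label{lem:collision}
We have
\[
\cB\le C\Big(\frac{\sigma^4S^3}n+\frac S{\sigma^2}\Big)
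\qquad\text{and}\qquad
\cB\le CT\Big(\frac{\sigma^2S}n+\frac1{\sigma^2}\Big).
\]
\end{lemma}

In case (i) we have $S\le48\Lambda^3$, and we use the first bound. In case (ii) we have $T\le2\Lambda^2$ and $S/n\le\Lambda^{-59}$, and we use the second. Since $n\ge\Lambda^{100}$, in both cases
\begin{equation}\label{eq:small}
\cB\le\Lambda^{-24},\qquad \cQ_T\le\Lambda^4,\qquad \sum_{t<T}\EE[\delta_tb_t]\le\sqrt{\cQ_T\cB}\le\Lambda^{-10}.
\end{equation}

\paragraph{Step 4: Tracking the potential.}
Apply Lemma~\ref{lem:step} at each round and take expectations. The terms linear in $\Delta_t$ vanish.

On $\cG$ we have $\|u_0-e\|\le10\lambda/\sigma$ and $h(M_0)\ge0.9$. We always have $F\ge\log\xi$. So \eqref{eq:s3} and \eqref{eq:small} yield
\begin{equation}\label{eq:Flower}
\EE F(M_R)\ge-1-36\theta\cQ_R .
\end{equation}
Similarly, \eqref{eq:s1} gives $\EE\ip e{u_t}\le1.01$ for all $t\le T$. By \eqref{eq:conserve}, $\EE h(M_R)\le1.02$, and hence $\EE\Psi(M_R)\le3$.

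The vector $v$ is $\cF_T$-measurable, so
\[
(I-\rho M_T)(v-u_T)=\EE[(I-\rho A)(v-u^*)\mid\cF_T].
\]
With \eqref{eq:v}, this gives $\|u_T-u^*\|\le(2\lambda+1)\Lambda^{-8}\le\Lambda^{-7}$. It follows that
\[
\theta\,\EE\|u^*\|^2=2\EE\ip e{u^*}-1\le1.1 .
\]
We have not yet used the accuracy of $\hat u$. Applying the argument to the empty protocol therefore proves the first assertion of the theorem.

Finally, sum \eqref{eq:s2} over the at most $\Lambda^2$ added rounds, in which $E_t=E_R$. By Cauchy--Schwarz,
\begin{equation}\label{eq:proj}
\EE\|E_R(u^*-u_R)\|\le4\lambda^2\Lambda\sqrt{\cB}+\Lambda^{-7}\le2\Lambda^{-7}.
\end{equation}

\paragraph{Step 5: Concluding.}
Using \eqref{eq:conserve} for $M_R$ and for $A$, and expanding the squares, we obtain
\[
\theta\|u^*-\hat u\|^2=\theta\|u_R-\hat u\|^2+h(M_R)+2\ip{e-\theta\hat u}{u^*-u_R}.
\]
The vector $e-\theta\hat u$ lies in the range of $E_R$ and has norm at most $3$. By \eqref{eq:proj} and Markov's inequality, the last term exceeds $\xi$ in absolute value with probability at most $0.1$. The accuracy assumption then implies that $h(M_R)\le2\xi$, and so $\Psi(M_R)\le5\xi$, with probability at least $0.4$. Using $\log\Psi\le\Psi$ on the complementary event gives
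\[
\EE F(M_R)\le0.4\log(5\xi)+3 .
\]
Compare this with \eqref{eq:Flower}. For small $\xi_0$ we get $36\theta\cQ_R\ge\frac13\log(1/\xi)$, and therefore
\[
\cQ_R\ge\frac\lambda{216}\log\frac1\xi .
\]
Both conclusions now follow from \eqref{eq:Q}. \qed

\subsection{Proof of Theorem~\ref{thm:lower} and Corollary~\ref{cor:players}}\label{app:lower}

Let $n=\lfloor d/2\rfloor$. We construct instances with $x,y\in\RR^{2n}$. If $d$ is odd, give each variable an uncoupled coordinate with cost $t^2/2$. Put $\alpha=\sqrt\theta/4$. In every instance, machine $i$ needs only $A_i$, and $x^*=\alpha u^*$.

We verify the scale conditions on the event $\theta\|u^*\|^2\le8$, on which $\|x^*\|^2\le1/2$. Since $W_2(z^*)=-W_1(z^*)$, it suffices to bound $W_1(z^*)$.

\paragraph{Step 1: The individual components.}
Suppose that $\sqrt{\kappa_f}\ge K/3$; the case of $\kappa_g$ is symmetric. Take $\lambda=\sqrt{\kappa_f}/2$, $B_i=0$ and $g_i(y)=\frac12\|y\|^2$. Define
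\[
G_i=\lambda^2\big((1+\rho^2)I-2\rho(A_i+A_i^\top)\big),
\]
\begin{equation}\label{eq:fi}
f_1(x)=\tfrac12x^\top G_1x,\qquad f_2(x)=\tfrac12x^\top G_2x-2\alpha\lambda^2e^\top(I-\rho A_2)x .
\end{equation}
The matrix $A_i+A_i^\top$ is symmetric and orthogonal. Hence $G_i$ has eigenvalues $\lambda^2(1\pm\rho)^2\in[1,\kappa_f]$. Since $e^\top A_1=0$,
\[
\tfrac12(f_1+f_2)(x)=\tfrac{\lambda^2}2\|(I-\rho A)x-\alpha e\|^2+\text{const}.
\]
Thus $x^*=\alpha u^*$ and $y^*=0$. The two blocks of $x^*=(x',x'')$ satisfy $x''=\rho Ux'$, which gives $G_1x^*=\lambda^2\theta\,(x',-x'')$. Therefore
\begin{equation}\label{eq:grad}
\|\nabla f_1(x^*)\|\le2\lambda\|x^*\|\le K .
\end{equation}

\paragraph{Step 2: The coupling component.}
Suppose that $\kappa_B\ge K/3$. Take $\lambda=\kappa_B/3$, $\beta=\lambda\sqrt\rho$, and
\[
f_i(x)=\tfrac12\|x\|^2-\alpha\lambda\ip ex,\qquad g_i(y)=\tfrac12\|y\|^2+\alpha\beta\ip ey,\qquad B_i=\beta(I-2A_i)^\top .
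\]
Then $\|B_i\|\le\kappa_B$. The optimality conditions are
\[
y=\beta(I-A)x-\alpha\beta e,\qquad x+\beta(I-A^\top)y=\alpha\lambda e .
\]
Using $(I-\rho A)u^*=e$ and $1+\rho\lambda=\lambda$, one checks that they are solved by $x^*=\alpha u^*$ and $y^*=-\sqrt\rho\,Ax^*$. Hence $\|z^*\|\le1$ and $\|W_1(z^*)\|\le1+4\lambda\le2K$.

\paragraph{Step 3: The reduction.}
One of the cases above applies, and in each $K/9\le\lambda\le K$. Run the given protocol on the corresponding instance, stopping it if it exceeds its budget. Machine 1 projects its estimate of $x^*$ onto the unit ball and announces the nearest point $\hat x$ of an $\eps$-net. This costs at most two rounds and $O(n\log(1/\eps))$ bits.

Set $\hat u=\hat x/\alpha$ and $\xi=64\eps^2$. By the first assertion of Theorem~\ref{thm:core} and Markov's inequality, $\theta\|u^*\|^2\le8$ with probability at least $6/7$. So, with probability at least $\frac67\cdot\frac23>\frac12$,
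\[
\theta\|\hat u-u^*\|^2=16\|\hat x-x^*\|^2\le\xi .
\]
We have $\Lambda\le(K/\eps)^2$, so the dimension and budget conditions of Theorem~\ref{thm:core} hold when $C$ is large enough. For large $K_0$, the cost of the announcement is less than half of each lower bound. This proves Theorem~\ref{thm:lower}.

\paragraph{Step 4: Two players.}
Take $2\lambda=\min\{\sqrt{\kappa_f},\sqrt{\kappa_g},\kappa_B\}$ and $B=2\lambda I$. With $f_1,f_2$ as in \eqref{eq:fi}, let $f=f_1$ and $g(y)=f_2^*(2\lambda y)$, where $f_2^*$ is the convex conjugate. The Hessians of $f$ and $g$ have eigenvalues in $[1,4\lambda^2]$. Maximizing over $y$ gives $f_1+f_2$, so $x^*=\alpha u^*$. Also $2\lambda y^*=-\nabla f_1(x^*)$, so $\|y^*\|\le\|x^*\|$ by \eqref{eq:grad}. Step 3 applies unchanged and proves Corollary~\ref{cor:players}. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

\paragraph{Step 1: Contraction.}
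The operator $W_i$ is the sum of a skew linear map of norm at most $K$ and the gradient of a $1$-strongly convex, $K^2$-smooth function. For two points $z,z'$, put $D=z-z'$, $G=W_i(z)-W_i(z')$ and $m=\ip GD$. Strong convexity gives $m\ge\|D\|^2$. By cocoercivity, the gradient part of $G$ has squared norm at most $K^2m$. Hence
\[
\|D+G/K\|^2\le3(\|D\|^2+m+\|D\|^2)\le9m,
\]
\[
\|D-G/K\|^2=\|D+G/K\|^2-\frac{4m}K\le\Big(1-\frac4{9K}\Big)\|D+G/K\|^2 .
\]
So $\mathcal R_i$, and therefore $\mathcal T$, contracts squared distances by the factor $1-4/(9K)$. The fixed point of $\mathcal T$ is given by $a_i^*=z^*+W_i(z^*)/K$. It satisfies $\|a^*\|^2\le18$ and $z^*=(a_1^*+a_2^*)/2$.

\paragraph{Step 2: Rounding.}
Each block has rounding variance at most $s^2/4\le\|r_i\|^2+s_0^2/4$. Projection does not increase the distance to $a^*$. The next iterate $a^+$ therefore satisfies
\begin{align*}
\EE[\|a^+-a^*\|^2\mid a]
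&\le\tfrac12\|a-a^*\|^2+\tfrac12\|\mathcal Ta-a^*\|^2-\tfrac14\|r\|^2+\tfrac14\big(\|r\|^2+s_0^2/2\big)\\
&\le\Big(1-\frac2{9K}\Big)\|a-a^*\|^2+\frac{s_0^2}8 .
\end{align*}
After $\lceil\frac{9K}2\log(50/\eps^2)\rceil$ iterations, $\EE\|a-a^*\|^2\le\frac23\eps^2$. The output then has mean squared error at most $\eps^2/3$, and Markov's inequality gives $\eps$-accuracy.

Since $\|r\|\le20$, the scale $s$ takes $O(\log(K/\eps))$ values. The rounded vector is $s/\sqrt{2d}$ times an integer vector of norm at most $2\sqrt{2d}$. There are $2^{O(d)}$ such vectors in $\RR^{2d}$. \qed

\section{Proof of Auxiliary Lemmas}

\subsection{Proof of Lemma~\ref{lem:step}}\label{app:step}

Evaluate all quantities along the segment $M+s\Delta$, $s\in[0,1]$, and let primes denote derivatives in $s$. We write $M$ for the current point. The block $M^\circ$, and hence $b$, is constant along the segment. The block structure gives
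\[
\Delta^2=0,\qquad \Delta^\top M\Delta=0,\qquad M\Delta=M^\circ\Delta,\qquad \Delta M=\Delta M^\circ .
\]

\paragraph{Derivatives of $u$.}
Let $w=\rho\Delta u$. Since $u=Ee+\rho Mu$, we have $\Delta u=\Delta Ee+\rho\Delta M^\circ u$. Consequently
\begin{equation}\label{eq:w}
\|Ew\|\le2\lambda b,\qquad \|Mw\|\le2\lambda b,\qquad \Delta w=0 .
\end{equation}
With $J=(I-\rho M)^{-1}$, whose norm is at most $\lambda$,
\[
u'=Jw=w+\rho JMw,\qquad u''=2\rho J\Delta u'=2\rho J\Delta(u'-w).
\]
Therefore
\begin{equation}\label{eq:u}
\|u'-w\|\le2\lambda^2b,\qquad \|Eu'\|\le4\lambda^2b,\qquad \|u''\|\le4\lambda^3\delta b .
\end{equation}
Integration proves \eqref{eq:s1} and \eqref{eq:s2}.

\paragraph{Derivatives of $q$.}
Put $p=\Sigma u$ and $a=\|p'\|$, so that $q=\|p\|^2$. For the error terms we use the crude bounds
\[
b\le\delta,\qquad \|p\|\le\lambda,\qquad \theta\lambda\le2,\qquad \|w\|,\ \|u'\|,\ a\le3\lambda^2\delta .
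\]
We have $\Sigma'=-\Delta^\top M-M^\top\Delta$ and $\Sigma''=-2\Delta^\top\Delta$. The block identities show that $\Sigma'w=0$. By \eqref{eq:w} and \eqref{eq:u},
\[
p'=\Sigma u'+\Sigma'u=w+\Sigma'u+O(\lambda^2b).
\]
Since $\Sigma'$ is symmetric, $w$ is orthogonal to $\Sigma'u$. Hence
\begin{equation}\label{eq:wa}
\|w\|\le a+O(\lambda^2b).
\end{equation}
Next,
\[
p''=\Sigma u''+2\Sigma'(u'-w)-2\Delta^\top\Delta u=-\tfrac2\rho\Delta^\top w+O(\lambda^3\delta b).
\]
As $q'=2\ip p{p'}$ and $q''=2a^2+2\ip p{p''}$, we obtain
\[
|q'|\le2\sqrt q\,a,\qquad q''\ge2a^2-6\delta\sqrt q\,a-O(\lambda^4\delta b).
\]

\paragraph{Derivatives of $h$.}
By \eqref{eq:conserve},
\[
h'=2\ip e{u'}-2\theta\ip u{u'},\qquad h''=2\ip{e-\theta u}{u''}-2\theta\|u'\|^2 .
\]
Note that $\ip uw=\ip pw+\ip{Mu}{Mw}$. Using \eqref{eq:w}, \eqref{eq:u} and \eqref{eq:wa}, we get
\[
|h'|\le2\theta\sqrt q\,a+O(\lambda^2b),\qquad h''\ge-2\theta a^2-O(\lambda^4\delta b).
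\]

\paragraph{The potential.}
Combining these bounds gives
\[
|\Psi'|\le6\theta\sqrt q\,a+O(\lambda^2b),\qquad \Psi''\ge2\theta a^2-12\theta\delta\sqrt q\,a-O(\lambda^4\delta b).
\]
Recall that $q\le2\Psi$, $\Psi\ge\xi$ and $\theta\le1/72$. Therefore
\begin{align*}
\Psi F''=\Psi''-\frac{(\Psi')^2}\Psi
&\ge(2\theta-72\theta^2)a^2-12\theta\delta\sqrt q\,a-O(\lambda^4\delta b/\xi)\\
&\ge\theta\big(a^2-12\delta\sqrt q\,a\big)-O(\lambda^4\delta b/\xi)\\
&\ge-36\theta\delta^2q-O(\lambda^4\delta b/\xi).
\end{align*}
Thus $F''\ge-72\theta\delta^2-O(\lambda^4\xi^{-2}\delta b)$, and Taylor's formula gives \eqref{eq:s3}. \qed

\subsection{Proof of Lemma~\ref{lem:haar}}\label{app:haar}

Let $X$ be skew-symmetric. The second derivative of $\tr(H_1^\top Ue^{sX})$ in $s$ has absolute value at most $\|H_1\|\|X\|_F^2$, and the same holds for $V$. So (F1) applies on $SO(n)^2$ with $k=n/8\le(n-2)/4-n/16$.

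For $\|G\|_F=1$, the function $\psi=\tr(G^\top A)$ is $1$-Lipschitz. Jensen's inequality gives, for all $t>0$,
\[
t\big(\EE_\nu[\psi\mid\mathcal A]-\EE_\nu\psi\big)\le\frac{4t^2}n+\log\frac1{\nu(\mathcal A)} .
\]
Optimizing over $t$ and $G$ proves the second claim.

For the first claim, invariance of Haar measure under $U\mapsto Ue^{sX}$ gives
\[
(\EE_\nu U)X=-\EE_\nu\big[U\tr(H_1^\top UX)\big].
\]
Take $X=X_{jk}=e_je_k^\top-e_ke_j^\top$, multiply on the right by $X_{jk}$, and sum over $j<k$. We have $\sum X_{jk}^2=-(n-1)I$ and $\sum\tr(GX_{jk})X_{jk}=G^\top-G$ for every $G$. It follows that
\[
(n-1)\EE_\nu U=H_1-\EE_\nu[UH_1^\top U].
\]
Hence $\|\EE_\nu U\|\le2\|H_1\|/(n-1)$, and likewise for $V$. \qed

\subsection{Proof of Lemma~\ref{lem:collision}}\label{app:collision}

We treat the rounds in which machine 1 speaks. The other rounds are symmetric. Put
\[
\mathcal H_t=\sigma(\Pi_t,Y_2)\subseteq\cF_t,\qquad X_t=M_{t,2}-M_{0,2}.
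\]
By Step 2 of \S\ref{app:core}, both $X_t$ and $E_t$ are $\mathcal H_t$-measurable. The transcript depends only on $(U,V)$, so $Z_1$ is independent of $\mathcal H_T$. Since $Y_1$ is $\cF_0$-measurable,
\begin{equation}\label{eq:noise}
M_{t,1}=Y_1-\sigma\,\EE[Z_1\mid\cF_t].
\end{equation}
The updates of machine 1 are thus increments of the posterior mean of its noise. That noise is independent of the directions against which we test the updates.

We also use a simple observation. If $\|X\|\le2$ and $\|M_{t,2}-X\|\le\eta$, then
\begin{equation}\label{eq:replace}
b_t\le\max_{P,Q\in\{E_t,X\}}\|P\Delta_tQ\|+3\eta\delta_t .
\end{equation}

\paragraph{The second bound.}
Let $P,Q\in\{E_t,X_t\}$. These matrices have operator norm at most $2$. On $\cG$, their squared Frobenius norms are at most $S$. By \eqref{eq:noise}, Jensen's inequality and (F2),
\[
\EE\|P\Delta_tQ\|^2\le4\sigma^2\,\EE\|PZ_1Q\|^2\le\frac{C\sigma^2}n\,\EE\big[\|P\|_F^2+\|Q\|_F^2\big]\le\frac{C\sigma^2S}n .
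\]
Apply \eqref{eq:replace} with $X=X_t$ and $\eta=\|M_0\|$. By \eqref{eq:good}, $\EE b_t^2\le C(\sigma^2S/n+\sigma^{-2})$. Summing over $t$ proves the second bound.

\paragraph{The first bound.}
Here the number of rounds may be large, so we group the rounds into epochs. Let $\tau_0=0$. Let $\tau_{k+1}$ be the first $t>\tau_k$ at which $\|X_t-X_{\tau_k}\|_F>1/\sigma$ or $t\in\{R,T\}$. These are stopping times for $(\mathcal H_t)$, and hence for $(\cF_t)$. Let $\mathcal N$ be the number of epochs.

In all but at most two epochs, $X_t$ moves by more than $1/\sigma$ in Frobenius norm. By orthogonality of martingale increments,
\[
\EE\mathcal N\le2+\sigma^2\,\EE\|X_T\|_F^2\le C\sigma^2S .
\]
Fix $k$, and let $P,Q\in\{E_{\tau_k},X_{\tau_k}\}$, with $P=Q=0$ if epoch $k$ does not occur. These matrices are $\mathcal H_{\tau_k}$-measurable. By \eqref{eq:noise}, after time $\tau_k$ the matrices $P(M_{t+1,1}-M_{t,1})Q$ are the increments of the martingale $-\sigma\EE[PZ_1Q\mid\cF_t]$. Therefore
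\[
\EE\sum_{\tau_k\le t<\tau_{k+1}}\|P(M_{t+1,1}-M_{t,1})Q\|_F^2
\le\sigma^2\,\EE\|PZ_1Q\|_F^2
\le\frac{\sigma^2}n\,\EE\big[\|P\|_F^2\|Q\|_F^2\big].
\]
Summing over $k$ and the four pairs $(P,Q)$ gives at most
\[
\frac{C\sigma^2S^2\,\EE\mathcal N}n\le\frac{C\sigma^4S^3}n .
\]

Within epoch $k$ we have $E_t=E_{\tau_k}$ and $\|M_{t,2}-X_{\tau_k}\|\le1/\sigma+\|M_0\|$. The latter is at most $11/\sigma$ on $\cG$. Apply \eqref{eq:replace} with $X=X_{\tau_k}$. Its last term contributes at most $C\cQ_T/\sigma^2+1/n$ to $\cB$, and $\cQ_T\le S+1$ by \eqref{eq:Q}. Adding the two contributions proves the first bound. \qed

\end{document}
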